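\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\kk{\mathbf{k}}
\def\cd{\mathcal{D}}
\def\ck{\mathcal{K}}
\def\cl{\mathcal{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the Gromov width of wandering domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set is wandering for a map if its iterates are pairwise disjoint. We show that every wandering set of a bounded Hamiltonian perturbation of a uniformly convex integrable map of $T^*\TT^n$ has finite Gromov width, and that the width is $o(\sqrt{\eps})$ for a perturbation of size $\eps$. The set may be unbounded and of infinite volume. This answers the finiteness question of Lazzarini, Marco and Sauzin. The proof rests on a sharp barrier theorem for the product of a torus with an arbitrary convex set.
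\end{abstract}

\maketitle

\section{Introduction}

Removing a thin set from a symplectic manifold can lower its Gromov width. Biran \cite{biran} found the first examples and called such sets barriers. In this paper we find a large class of barriers in the cotangent bundle of a torus, and use them to settle a question from Hamiltonian dynamics.

A set $W$ is wandering for a diffeomorphism $\Psi$ if the sets $\Psi^j(W)$, $j\in\ZZ$, are pairwise disjoint. Marco and Sauzin \cite{ms} discovered that arbitrarily small perturbations of an integrable twist map can have open wandering sets. Lazzarini, Marco and Sauzin \cite{lms} then showed that, for Gevrey perturbations, a wandering set confined to a fixed bounded range of actions has exponentially small volume. Without confinement the volume can be infinite, and in \cite[\S 1.4.2]{lms} they asked whether the Gromov width is nevertheless always finite, and whether it is exponentially small. Since wandering domains avoid the KAM tori, they proposed to look at the width of the complement of these tori, see also \cite[\S 4.4]{scha}. Hind \cite{hind} took up a model problem, where one removes from $\CC^2$ the union $\cl$ of the tori $L(k,l)=\{\pi|z_1|^2=k,\ \pi|z_2|^2=l\}$ with $k,l\in\NN$. He computed the width of $B^4(R)\setminus\cl$ for $R\le 5$ and $R=6$. Whether it stays bounded as $R\to\infty$ is unknown, and to our knowledge no upper bound for general wandering sets has been found.

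Here we bound wandering sets directly. Let $\TT=\RR/\ZZ$ and $\AA^n=\TT^n\times\RR^n$, with coordinates $(\theta,p)$ and symplectic form $dp\wedge d\theta$. We write $B^{2n}(a)=\{\pi|z|^2<a\}\subset\CC^n$, and for a subset $W$ of a $2n$-dimensional symplectic manifold we set
$$c_G(W)=\sup\{a \mid B^{2n}(a) \text{ embeds symplectically in } W\}.$$
Fix a smooth function $h:\RR^n\to\RR$ whose Hessian satisfies $D^2h\ge\mu\,\mathrm{Id}$ for some $\mu>0$. The time $1$ map of $h(p)$ is the integrable map $\Phi^h(\theta,p)=(\theta+\nabla h(p),p)$. By an \emph{$\eps$-perturbation} of $\Phi^h$ we mean the time $1$ map of a smooth Hamiltonian
$$H_t=h(p)+f_t(\theta,p),\qquad |f_t|\le\eps,\qquad 0\le t\le 1,$$
whose flow is an isotopy of $\AA^n$. Nothing is assumed about the derivatives of $f$, and $\eps$ need not be small. Put
$$\beta=\frac{2^n}{2^{n+1}-1}>\frac12 .$$

\begin{theorem}\label{main}
There is a constant $C=C(n,\mu)$ with the following properties. Let $\Psi$ be an $\eps$-perturbation of $\Phi^h$ and $W\subset\AA^n$.
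\begin{enumerate}
\item If $W$ is wandering for $\Psi$, then
$$c_G(W)\le C(\eps^\beta+\eps).$$
\item If $W,\Psi(W),\dots,\Psi^{N-1}(W)$ are pairwise disjoint and $N\ge n+2$, then
$$c_G(W)\le C\big(\eps^\beta+\eps+N^{-\beta/(1-\beta)}\big).$$
\item For $h=\frac12|p|^2$ and every $0<\eps\le1$, some $\eps$-perturbation of $\Phi^h$ has a wandering domain of Gromov width at least $C^{-1}\eps^{\frac12+\frac1{2n}}$.
\end{enumerate}
\end{theorem}

By (1) and (3), the best exponent valid in all dimensions is exactly $\frac12$. Statement (2) is a form of Poincar\'e recurrence in a phase space of infinite volume: a large ball returns to itself within $n+1$ steps, however it is embedded. The near-integrable maps of \cite{lms} are covered by the following consequence, since a Gevrey norm dominates the $C^1$ norm.

\begin{corollary}\label{maps}
Suppose also that $D^2h$ and $D^3h$ are bounded. There are $\eps_0,C>0$ such that, if $\Psi$ is an exact symplectic diffeomorphism of $\AA^n$ with $\|\Psi-\Phi^h\|_{C^1(\AA^n)}\le\eps\le\eps_0$, then every wandering set of $\Psi$ has Gromov width at most $C\eps^\beta$.
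\end{corollary}

These bounds are stronger than anything that can be deduced from the complement of the KAM tori. That complement may contain balls of capacity about $\sqrt\eps$, which is much larger than $\eps^\beta$, and for a generic quadratic $h$ the complement of the Diophantine tori has infinite width, see Proposition \ref{con2}. Two questions are left open. We do not decide whether the width of a wandering set is exponentially small for Gevrey perturbations; by (3) this would require more than a $C^0$ bound on $f$. Nor do we decide whether $c_G(\CC^2\setminus\cl)$ is finite.

The barriers we use lie in the extended phase space. Let $K\subset\RR^d$ be closed and convex. For each $v\in\ZZ^d\setminus\{0\}$ such that $\langle v,\cdot\rangle$ is bounded above on $K$, define the affine function
$$\ell_v(p)=\sup_{p'\in K}\langle v,p'\rangle-\langle v,p\rangle ,$$
and for $w>0$ let
$$K_w=\{p\in K\mid \ell_v(p)\ge w \text{ for all such } v\}.$$
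Thus $K_w$ is obtained by moving every rational supporting hyperplane of $K$ inwards by lattice distance $w$.

\begin{theorem}\label{barrier}
If $K_w$ is nonempty, then
$$c_G\big(\TT^d\times(K\setminus K_w)\big)\le d\,w .$$
\end{theorem}

The bound does not depend on $K$, which can be curved or unbounded, and this is what we need for Theorem \ref{main}. It is sharp in every dimension, as we will see by taking $K$ to be an orthant. In that case the theorem follows from the computation by Gutt and Hutchings \cite{gh} of the capacities of a union of cylinders. When $K$ is the standard simplex of size $R=(d+1)w$, the set $K_w$ is a point. We then recover, for balls avoiding the toric boundary, the bound of Biran and Cornea \cite{bc} for the complement of the Clifford torus, which gives the values $2$ and $4$ in \cite{hind} at $R=3$ and $R=6$. The closest earlier result is due to Faisal \cite[Theorem 5]{faisal}. He shows that in a closed toric manifold with moment polytope $K$, a closed aspherical spin Lagrangian of minimal area $w$ meets the preimage of $K_w$, and deduces the corresponding bound on balls for monotone toric manifolds. The minimal area there takes into account all spheres of the toric manifold, so that result does not give a bound which is uniform in $K$.

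The lower bounds come from explicit constructions, given in Section \ref{constructions}. The upper bounds are proved in Section \ref{obstructions}. We first use the iterates of $W$ to build a ball of one more degree of freedom, in the spirit of Lalonde and McDuff \cite{lm}. This ball lies in a thin neighborhood of a convex hypersurface, and a Diophantine estimate shows that it avoids a barrier from Theorem \ref{barrier}. The proof of Theorem \ref{barrier} uses microlocal sheaves, which were introduced to nonsqueezing problems by Tamarkin \cite{tam}, Chiu \cite{chiu} and Guillermou \cite{gui}. Its main step is modeled on the Koszul complex proof of the Brian\c{c}on--Skoda theorem, see \cite[\S 9.6]{laz}.

\section{Constructions}\label{constructions}

We begin with Theorem \ref{main}(3). The idea of pushing a small box steadily through the actions is taken from \cite{ms, lms}.

\begin{proposition}\label{con1}
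Let $h=\frac12|p|^2$ and let $k\ge2$ be an integer. There is a $(2n+2)k^{-2n}$-perturbation of $\Phi^h$ with a wandering domain of Gromov width at least $\frac12k^{-n-1}$.
\end{proposition}

Theorem \ref{main}(3) follows by choosing the least $k$ with $(2n+2)k^{-2n}\le\eps$.

\begin{proof}
Set $Q=k^{n-1}$, $r=k^{-n}$ and $s=1/(8k)$.

\medskip

{\bf 1. The moving box.}

\medskip

For $t\in\RR$ let
$$\bar p(t)=\Big(\frac{5rt}{Q},\frac1k,\frac1{k^2},\dots,\frac1{k^{n-1}}\Big),\qquad \bar\theta(t)=\int_0^t\bar p(t')\,dt',$$
and define
$$P_t=\{|\theta-\bar\theta(t)|_\infty<s,\ |p-\bar p(t)|_\infty<r\}\subset\AA^n.$$
Let $P_t^+$ be the closed box with the same center and twice the size. We claim that $P^+_t\cap P^+_{t+j}=\emptyset$ for every integer $j\ne0$. If $|j|\ge Q$, the $p_1$ coordinates of the centers differ by at least $5r$. If $0<|j|<Q$, let $i\le n-1$ be the least index for which $k^i$ does not divide $j$. The $\theta_{i+1}$ coordinates of the centers differ by $j/k^i$, whose distance from $\ZZ$ is at least $1/k=8s$. This proves the claim.

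\medskip

{\bf 2. The Hamiltonian.}

\medskip

Choose a smooth function $\chi:\RR^{2n}\to[0,1]$, equal to $1$ on $[-1,1]^{2n}$ and supported in $(-2,2)^{2n}$. Define a function supported in $P^+_t$ by
$$g_t=-\chi\Big(\frac{\theta-\bar\theta(t)}{s},\frac{p-\bar p(t)}{r}\Big)\Big(\frac12|p-\bar p(t)|^2+\frac{5r}{Q}\big(\theta_1-\bar\theta_1(t)\big)\Big),$$
and let $f_t=\sum_{j\in\ZZ}g_{t+j}$. The sum is locally finite and its terms have disjoint supports. Hence $f$ is smooth and $1$-periodic in $t$, and since $s/Q=r/8$ we have
$$|f_t|\le 2nr^2+10rs/Q\le(2n+2)k^{-2n}.$$
The first derivatives of $f_t$ are bounded, so the flow of $h+f_t$ is complete. On $P_t$ Hamilton's equations read $\dot\theta=\bar p(t)$ and $\dot p=\bar p\,'(t)$. Therefore the time $1$ map satisfies $\Psi^j(P_0)=P_j$, and $P_0$ is wandering. Finally, $P_0$ is a product of $n$ rectangles of area $4rs=\frac12k^{-n-1}$, so it contains a ball of this capacity.
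\end{proof}

For the remaining constructions let $\Delta(a)=\{p_i>0,\ \sum p_i<a\}\subset\RR^d$. It is a standard fact, going back to Traynor \cite{traynor}, see also \cite{schbook}, that
\begin{equation}\label{simplex}
c_G(\TT^d\times\Delta(a))\ge a .
\end{equation}
The same holds for the image of $\Delta(a)$ under $GL(d,\ZZ)$ and translations, as these maps lift to symplectomorphisms of $\AA^d$. If $K=[0,\infty)^d$, then $K_w=[w,\infty)^d$ and $\Delta(dw)\subset K\setminus K_w$. So equality holds in Theorem \ref{barrier}.

Next we explain why Theorem \ref{main} cannot be obtained by removing KAM tori. The second statement below is a direct consequence of the well known fact that irrational slabs have infinite width.

\begin{proposition}\label{con2}
\leavevmode
\begin{enumerate}
\item For the time $1$ map of $\frac12|p|^2+\eps\cos2\pi\theta_1$, the complement of all invariant graphs over $\TT^n$ which carry a dense orbit has Gromov width at least $8\sqrt\eps/\pi$.
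\item Let $h=\frac12\langle Ap,p\rangle$, where the positive definite matrix $A$ is not a real multiple of a rational matrix. For $\gamma,\nu>0$ let $\ck$ be the set of $p$ such that
$$|\langle k,Ap\rangle-l|\ge\gamma|k|^{-\nu}\quad\text{for all } k\in\ZZ^n\setminus\{0\},\ l\in\ZZ.$$
Then $c_G(\TT^n\times(\RR^n\setminus\ck))=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the first integral $\frac12p_1^2+\eps\cos2\pi\theta_1$ is constant on such a graph. Evaluating at $\theta_1=0$, the constant is at least $\eps$. The set where the integral is less than $\eps$ is the product of a disk of area $8\sqrt\eps/\pi$ with $\AA^{n-1}$, and the claim follows.

For (2), if all the vectors $Ae_i$ and $A(e_1+e_i)$ were proportional to rational vectors, then $A$ would be proportional to a rational matrix. So there is $k\in\ZZ^n$ such that two entries of $u=Ak$ have irrational ratio. The slab $\{|\langle u,p\rangle|<\gamma|k|^{-\nu}\}$ is disjoint from $\ck$. Apply the Euclidean algorithm to these two entries, and then reduce the other entries modulo one of the remainders. This gives bases $b_1,\dots,b_n$ of $\ZZ^n$ with all $|\langle u,b_i\rangle|$ as small as we like. Hence for every $a$ the slab contains an image of $\Delta(a)$ under $GL(n,\ZZ)$, and we conclude by \eqref{simplex}.
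\end{proof}

\section{Obstructions}\label{obstructions}

\subsection{Balls near a convex hypersurface}

In this subsection we assume Theorem \ref{barrier} and deduce Theorem \ref{main}(1),(2) and Corollary \ref{maps}. Write $(\theta,p,s,E)$ for the coordinates on $\AA^{n+1}=\AA^n\times\TT\times\RR$, with symplectic form $dp\wedge d\theta+dE\wedge ds$. The key estimate is for the shell
$$X_\delta=\{-\delta<E+h(p)<0\}\subset\AA^{n+1},$$
which has infinite volume.

\begin{proposition}\label{shell}
There is $C_1=C_1(n,\mu)$ such that for all $\delta>0$
$$c_G(X_\delta)\le(n+1)(\delta+C_1\delta^\beta).$$
\end{proposition}

We need a lemma on rational approximation. With $\frac12$ in place of $\beta$ it is immediate: take $q=\lceil\delta^{-1/2}\rceil$ and $m$ nearest to $q\alpha$. To do better we use Khinchin's flatness theorem, see \cite{kl}. It provides a constant $\kappa=\kappa(n)$ such that, if a convex body in a vector space of dimension at most $n+1$ contains no point of a lattice $\Gamma$, then some primitive element of the dual lattice $\Gamma^*$ has oscillation at most $\kappa$ on the body.

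\begin{lemma}\label{dioph}
Let $\alpha\in\RR^n$, $0<\delta\le1$ and $w>\kappa\delta^\beta$. There are $m\in\ZZ^n$ and an integer $q\ge1$ with
$$q\delta+\frac{|m-q\alpha|^2}{q}\le3w.$$
\end{lemma}

\begin{proof}
Suppose not. We construct a decreasing chain of rational affine subspaces $S\subset\RR^n$.

Given $S$, let $S_0$ be the parallel linear subspace and $\alpha_S$ the orthogonal projection of $\alpha$ to $S$. The points $(m-q\alpha_S,q)$, where $(m,q)\in\ZZ^{n+1}$ lies in the span of $S\times\{1\}$, form a lattice $\Gamma_S$ in $S_0\times\RR$. Its $q$ coordinates form a group $q_S\ZZ$ with $q_S\ge1$, and $S_0\cap\ZZ^n$ has covolume at least $1$ in $S_0$. So the covolume $D$ of $\Gamma_S$ satisfies $D\ge q_S\ge1$. Put
$$\sigma=\big(\delta+|\alpha-\alpha_S|^2\big)^{1/2},\qquad y(S)=\kappa D\sigma/w .$$

For a point $(x,q)=(m-q\alpha_S,q)$ of $\Gamma_S$ with $q>0$, Pythagoras gives
$$q\delta+|m-q\alpha|^2/q=q\sigma^2+|x|^2/q .$$
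By our assumption, then, the cylinder $\{|x|\le w/\sigma,\ w/\sigma^2\le q\le2w/\sigma^2\}$ contains no point of $\Gamma_S$. The flatness theorem gives a primitive element $\langle k,x\rangle+\lambda q$ of $\Gamma_S^*$, with $k\in S_0$ and
\begin{equation}\label{flat}
|k|\sigma+|\lambda|\le\kappa\sigma^2/w .
\end{equation}
There are two cases.

If $k\ne0$, let $S'=\{\alpha_S+x\mid x\in S_0,\ \langle k,x\rangle+\lambda=0\}$. This is a rational hyperplane in $S$, at distance $|\lambda|/|k|$ from $\alpha_S$, so the corresponding quantity $\sigma'$ is at most $\sigma+|\lambda|/|k|$. The volume preserving shear $(x,q)\mapsto(x-q(\alpha_{S'}-\alpha_S),q)$ carries our functional to $\langle k,x\rangle$, and carries its kernel in $\Gamma_S$ to $\Gamma_{S'}$. Hence $\Gamma_{S'}$ has covolume $D'=|k|D$. By \eqref{flat} and $D\ge1$ we get $D'\sigma'\le\kappa D^2\sigma^2/w$, that is, $y(S')\le y(S)^2$. We replace $S$ by $S'$ and continue.

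If $k=0$, then $|\lambda|=1/q_S\ge1/D$. Now \eqref{flat} gives $w\le\kappa D\sigma^2\le\kappa D^2\sigma^2$, that is, $\kappa\le w\,y(S)^2$.

Start from $S=\RR^n$, where $y=\kappa\sqrt\delta/w$. The second case must occur after some number $i\le n$ of steps, and then
$$\kappa\le w\big(\kappa\sqrt\delta/w\big)^{2^{i+1}}.$$
Therefore $w\le\kappa\,\delta^{2^i/(2^{i+1}-1)}\le\kappa\delta^\beta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shell}]
Let $K=\{(p,E)\mid E+h(p)\le0\}$ and $g=-E-h(p)$. The nonzero integer vectors which are bounded above on $K$ are the $v=(m,q)$ with $q\ge1$. For these,
$$\ell_v(p,E)=qg+\sup_{p'}\big(\langle m,p'-p\rangle-q(h(p')-h(p))\big).$$
The supremum is nonnegative, and $h(p')-h(p)\ge\langle\nabla h(p),p'-p\rangle+\frac\mu2|p'-p|^2$. Thus
\begin{equation}\label{weights}
qg\le\ell_v(p,E)\le qg+\frac{|m-q\nabla h(p)|^2}{2\mu q}.
\end{equation}
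The first inequality shows that $K_w\supset\{g\ge w\}$, so $K_w$ is nonempty for all $w$.

Now suppose $0<g<\delta$ at $(p,E)$. If $\delta\le1$, then Lemma \ref{dioph} with $\alpha=\nabla h(p)$ and \eqref{weights} give a $v$ with $\ell_v(p,E)\le C_1\delta^\beta$. If $\delta>1$, take $q=1$ and $m$ nearest to $\nabla h(p)$, so that $\ell_v(p,E)<\delta+n/(8\mu)$. For a suitable $C_1$, in both cases $(p,E)\notin K_w$ where $w=\delta+C_1\delta^\beta$. The proposition follows from Theorem \ref{barrier} with $d=n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1),(2)]
Statement (1) follows from (2) by letting $N\to\infty$, so we prove (2).

We first make the Hamiltonian periodic. Write its flow as $\Phi^{th}\circ\Theta^t$. Choose $\sigma:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, with $0\le\sigma'\le2$. The path $\Phi^{th}\circ\Theta^{\sigma(t)}$ also ends at $\Psi$, and is generated by
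$$h+\sigma'(t)\,f_{\sigma(t)}\circ\Phi^{(\sigma(t)-t)h}.$$
So we may assume $H_t=h+f_t$ is smooth and $1$-periodic in $t\in\RR$, with $|f_t|\le2\eps$. Let $\phi^t$ be its flow. Then $\phi^{t+j}=\phi^t\circ\Psi^j$ for $j\in\ZZ$.

Let $B\subset W$ be the image of a symplectic embedding of $B^{2n}(a)$. Define
\begin{gather*}
\iota:B\times(0,N)\times(0,a/N)\to\AA^{n+1},\\
\iota(z,s,u)=\big(\phi^s(z),\ s\bmod1,\ u-H_s(\phi^s(z))\big).
\end{gather*}
This is a flow box for the Hamiltonian $E+H_s$, so it pulls back the symplectic form to $dp\wedge d\theta+du\wedge ds$. If $\iota(z,s,u)=\iota(z',s',u')$, then $s'=s+j$ for an integer $j$ with $|j|<N$, and $z=\Psi^j(z')$. Our hypothesis on $W$ forces $j=0$. Hence $\iota$ is an embedding.

The domain of $\iota$ is the product of $B$ with a rectangle of area $a$, so it contains a copy of $B^{2n+2}(a)$. On the image we have $-2\eps<E+h(p)<2\eps+a/N$. After a translation in $E$ the image therefore lies in $X_\delta$ with $\delta=4\eps+a/N$, and Proposition \ref{shell} gives
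$$a\le(n+1)\Big(4\eps+\frac aN+C_1\Big(4\eps+\frac aN\Big)^\beta\Big).$$
Since $N\ge n+2$, the term $(n+1)a/N$ can be absorbed on the left. We obtain $a\le C_2(\eps+\eps^\beta+(a/N)^\beta)$ with $C_2=C_2(n,\mu)$. Hence either $a\le2C_2(\eps+\eps^\beta)$ or $a^{1-\beta}\le2C_2N^{-\beta}$, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maps}]
The map $\Theta=(\Phi^h)^{-1}\circ\Psi$ is exact symplectic, and by the bounds on $D^2h$ and $D^3h$ it is $O(\eps)$ close to the identity in $C^1(\AA^n)$. For small $\eps$ it therefore has a generating function $S$ on $\AA^n$. That is, $\Theta(\theta,p)=(\theta',p')$ is determined by
$$\theta'=\theta+\partial_{p'}S(\theta,p'),\qquad p=p'+\partial_\theta S(\theta,p'),$$
and the first and second derivatives of $S$ are $O(\eps)$. The functions $tS$, $0\le t\le1$, define an isotopy $\Theta^t$ from the identity to $\Theta$. By the Hamilton--Jacobi equation its Hamiltonian is $k_t(\theta',p')=S(\theta,p')$, where $\theta$ is the angle of $(\Theta^t)^{-1}(\theta',p')$. As $\TT^n$ is compact, $k_t(\theta',p')=S(0,p')+O(\eps)$ uniformly.

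The isotopy $\Phi^{th}\circ\Theta^t$ is generated by $h+k_t\circ\Phi^{-th}$, and $\Phi^{th}$ preserves $p$. So $\Psi$ is an $O(\eps)$-perturbation of $\Phi^{h_1}$, where $h_1=h+S(0,\cdot)$. For small $\eps$ we have $D^2h_1\ge\frac\mu2\,\mathrm{Id}$, and Theorem \ref{main}(1) applies.
\end{proof}

\subsection{Balls avoiding a convex set of tori}

It remains to prove Theorem \ref{barrier}. After shrinking the ball slightly, we may assume we are given a symplectic embedding of a neighborhood of $\overline{B^{2d}(a)}$ into $\TT^d\times(K\setminus K_w)$. We must show $a\le dw$.

\subsubsection{Outline.}

We lift the ball to the universal cover, where it is disjoint from its images under deck transformations. The lifted ball carries a sheaf $F$ whose torsion order is almost $a$.

Each function $\ell_v$ is nonnegative over the ball, and so defines a morphism from $F$ to a deck translate of $F$. We form the Koszul complex of finitely many of these morphisms. Since the translates are disjoint, $F$ is a direct summand of this complex.

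On the other hand, over a region where some $\ell_v$ is less than $w$, the Koszul complex is $w$-torsion. Such regions cover the ball. Radial projection from a point of $K_w$ lets us arrange them in only $d$ layers, so the complex, and hence $F$, is $dw$-torsion.

\subsubsection{Sheaves.}

We recall what we need from \cite{tam, gks, gs}; a convenient summary is \cite[\S 3]{ai}. Fix a field $\kk$ and a connected manifold $M$. We work in the bounded derived category of sheaves of $\kk$-vector spaces on $M\times\RR$, and write $t$ for the coordinate on $\RR$. For a locally closed set $Y$, the constant sheaf on $Y$ extended by zero is $\kk_Y$. Convolution with proper supports in the variable $t$ is denoted by $\star$. It is associative and commutative, and preserves distinguished triangles in each variable.

Tamarkin's category $\cd(M)$ is the full triangulated subcategory of objects $F$ for which the natural map $\kk_{\{t\ge0\}}\star F\to F$ is an isomorphism. For a compact set $A\subset T^*M$, the subcategory $\cd_A(M)$ consists of those $F$ such that every point $(z,t;\zeta,\eta)$ of the microsupport of $F$ with $\eta>0$ satisfies $(z,\zeta/\eta)\in A$.

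For a continuous function $g$ on $M$, let $T_g$ be the direct image under $(z,t)\mapsto(z,t+g(z))$. On $\cd(M)$ we have $T_gF\cong\kk_{\{t\ge g\}}\star F$. If $g$ is smooth, then
\begin{equation}\label{shift}
T_g\,\cd_A(M)=\cd_{A-dg}(M),
\end{equation}
where $A-dg$ is the fiberwise translate of $A$. If $g\ge0$, the exact sequence
$$0\to\kk_{\{0\le t<g\}}\to\kk_{\{t\ge0\}}\to\kk_{\{t\ge g\}}\to0$$
gives a distinguished triangle
\begin{equation}\label{triangle}
\kk_{\{0\le t<g\}}\star F\to F\to T_gF\xrightarrow{+1}.
\end{equation}
When $g$ is a constant $c\ge0$, the second arrow is written $\tau_c(F)$, and $F$ is called \emph{$c$-torsion} if $\tau_c(F)=0$.

\begin{theorem}[Tamarkin; Guillermou, Kashiwara and Schapira]\label{known}
Let $A,A'\subset T^*M$ be compact.
\begin{enumerate}
\item An object of $\cd_A(M)$ is supported over the projection of $A$ to $M$.
\item If $A\cap A'=\emptyset$, then $\Hom(F,G)=0$ for all $F\in\cd_A(M)$ and $G\in\cd_{A'}(M)$.
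\item Let $\phi$ be the time $1$ map of a compactly supported Hamiltonian on $T^*M$. There is a triangulated autoequivalence of $\cd(M)$ which maps $\cd_A(M)$ to $\cd_{\phi(A)}(M)$ and commutes with the functors $T_c$, $c\in\RR$, and with the morphisms $\tau_c$, $c\ge0$.
\end{enumerate}
\end{theorem}

For (1) see \cite[\S 3.1]{ai}. Statement (2) is \cite[Theorem 3.2]{tam} and \cite[Theorem 4.28]{gs}. The functor in (3) is composition with the kernel of \cite{gks}, see \cite[Proposition 4.29]{gs}. It commutes with $T_c$ and $\tau_c$ because this kernel depends on the two $t$ variables only through their difference, see \cite{gui}.

We will also use the following standard properties of torsion.

\begin{lemma}\label{tors}
In $\cd(M)$:
\begin{enumerate}
\item retracts and finite direct sums of $c$-torsion objects are $c$-torsion;
\item if $G$ is $c$-torsion, then so is $G\star F$ for every $F$;
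\item if $F'\to F\to F''\xrightarrow{+1}$ is distinguished, $F'$ is $c'$-torsion and $F''$ is $c''$-torsion, then $F$ is $(c'+c'')$-torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the naturality of $\tau_c$, and (2) holds because $\tau_c(G\star F)=\tau_c(G)\star F$. For (3), the composition of $\tau_{c''}(F)$ with $T_{c''}F\to T_{c''}F''$ vanishes. So $\tau_{c''}(F)$ factors through $T_{c''}F'$, and composing further with $\tau_{c'}$ gives zero.
\end{proof}

\subsubsection{A sheaf carried by the ball.}

Identify the universal cover of $\AA^d$ with the cotangent bundle $T^*\RR^d$ of $p$-space, using $\xi=-\theta$ as fiber coordinate. The deck transformations are $\xi\mapsto\xi+v$ with $v\in\ZZ^d$. Let $\tilde B\subset T^*\RR^d$ be a lift of our closed ball. Since the ball is embedded in $\AA^d$,
\begin{equation}\label{disjoint}
\tilde B\cap(\tilde B+v)=\emptyset\qquad\text{for all } v\in\ZZ^d\setminus\{0\}.
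\end{equation}
To obtain the sharp constant we add $d$ auxiliary variables. From now on $M=\RR^d\times\RR^d$, with coordinates $z=(p,x)$ and dual coordinates $\zeta=(\xi,y)$. Thus $T^*M=T^*\RR^d\times T^*\RR^d$.

\begin{lemma}\label{test}
For each $0<b<a$ there are a compact set $A\subset\tilde B\times T^*\RR^d$ and an object $F\in\cd_A(M)$ such that
\begin{enumerate}
\item $F$ is not $c$-torsion for any $c\le b$;
\item $\Hom(F,T_cF[j])=0$ for all $c\in\RR$ and all $j<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=\pi R^2$. Since $\int_0^R2\sqrt{R^2-\rho^2}\,d\rho=a/2$, there is a smooth radial function $f\ge0$ on $M$, supported in $\{|z|<R\}$, such that
$$2f(0)>b,\qquad |z|^2+\tfrac14|df(z)|^2\le R^2\ \text{ on }\supp f .$$
Let $F_0=\kk_{\{-f\le t<f\}}$. This is the kernel of the surjection $\kk_{\{t\ge-f\}}\to\kk_{\{t\ge f\}}$, and it vanishes away from $\supp f$. Hence $F_0\in\cd_{A_0}(M)$, where
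$$A_0=\{(z,\pm df(z))\mid z\in\supp f\}.$$
Over $z=0$ the sheaf $F_0$ is constant on an interval of length $2f(0)>b$. So for $c\le b$ the map $\tau_c(F_0)$ is nonzero on a stalk, and $F_0$ satisfies (1). It satisfies (2) because there are no negative $\mathrm{Ext}$ groups between two sheaves.

Next consider the linear symplectomorphism $L$ of $T^*\RR^d\times T^*\RR^d$ given by
$$L\big((p,\xi),(x,y)\big)=\big((p-\tfrac y2,\ x+\tfrac\xi2),\ (x-\tfrac\xi2,\ p+\tfrac y2)\big).$$
At a point of $A_0$ the covector $\zeta$ is a multiple of $z$, since $f$ is radial. Therefore
$$|p-\tfrac y2|^2+|x+\tfrac\xi2|^2=|z|^2+\tfrac14|\zeta|^2\le R^2,$$
and $L(A_0)\subset\overline{B^{2d}(a)}\times T^*\RR^d$. By the extension after restriction principle, see \cite{schbook}, there is a Hamiltonian diffeomorphism $\chi$ of $T^*\RR^d$ taking $\overline{B^{2d}(a)}$ to $\tilde B$. The linear symplectic group is connected, so $(\chi\times\mathrm{Id})\circ L$ is the time $1$ map of a Hamiltonian isotopy. Cutting off the Hamiltonian away from the trace of $A_0$, we get a compactly supported $\phi$ with $A=\phi(A_0)\subset\tilde B\times T^*\RR^d$. Let $F$ be the image of $F_0$ under the equivalence in Theorem \ref{known}(3). This equivalence preserves properties (1) and (2).
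\end{proof}

We fix $b<a$ and the corresponding $F$.

\subsubsection{The Koszul complex.}

Let $Z\subset K\setminus K_w$ be the projection of $\tilde B$ to $p$-space. By compactness there are finitely many vectors $v_1,\dots,v_r$ such that, at each point of $Z$, at least one of the functions $\ell_i=\ell_{v_i}$ is less than $w$. All the $\ell_i$ are nonnegative on $Z$, because $Z\subset K$. We regard them as functions on $M$ independent of $x$, and set
$$C_i=\kk_{\{0\le t<\max(\ell_i,0)\}},\qquad G_0=F,\qquad G_i=C_i\star G_{i-1}.$$
The Koszul complex is $G=G_r$.

By Theorem \ref{known}(1), the object $F$ is supported over $Z\times\RR^d$, and hence so is every $G_i$. There we have $\max(\ell_i,0)=\ell_i$, so \eqref{triangle} becomes a distinguished triangle
\begin{equation}\label{koszul}
G_i\to G_{i-1}\to T_{\ell_i}G_{i-1}\xrightarrow{+1}.
\end{equation}

\begin{lemma}\label{retract}
$F$ is a retract of $G$.
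\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,r\}$ put $\ell_I=\sum_{i\in I}\ell_i$ and $v_I=\sum_{i\in I}v_i$. We claim that for nonempty $I$
\begin{equation}\label{vanish}
\Hom\big(F,\,T_{\ell_I}F[1-|I|]\big)=0 .
\end{equation}
Suppose first that $v_I\ne0$. By \eqref{shift}, the object $T_{\ell_I}F$ and all its shifts lie in $\cd_{A'}(M)$, where $A'$ is the translate of $A$ by $v_I$ in the variable $\xi$. By \eqref{disjoint} we have $A\cap A'=\emptyset$, so Theorem \ref{known}(2) applies. If instead $v_I=0$, then $\ell_I$ is constant and $|I|\ge2$, and the claim is Lemma \ref{test}(2).

Rotating \eqref{koszul}, we see that $G_i$ is an extension of $G_{i-1}$ by $T_{\ell_i}G_{i-1}[-1]$. By induction, $G_{i-1}$ is an iterated extension of the objects $T_{\ell_J}F[-|J|]$ with $J\subset\{1,\dots,i-1\}$. So $T_{\ell_i}G_{i-1}$ is an iterated extension of the objects $T_{\ell_I}F[1-|I|]$ with $I=J\cup\{i\}$, and \eqref{vanish} gives $\Hom(F,T_{\ell_i}G_{i-1})=0$. By \eqref{koszul}, every morphism $F\to G_{i-1}$ then lifts to $G_i$. Lifting the identity of $F=G_0$ step by step, we obtain a right inverse of the map $G\to F$.
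\end{proof}

\subsubsection{Torsion argument.}

For a locally closed set $Y\subset Z$ and an object $P$ of $\cd(M)$, write $P_Y=P\otimes\kk_{Y\times\RR^d\times\RR}$. This operation commutes with convolution, so it preserves $\cd(M)$.

\begin{lemma}\label{local}
If $\ell_i<w$ on $Y$ for some $i$, then $G_Y$ is $w$-torsion.
\end{lemma}

\begin{proof}
The sheaf $(C_i)_Y$ has nonzero stalks only where $0\le t<w$, and $T_w(C_i)_Y$ has nonzero stalks only where $t\ge w$. So every morphism from the first to the second is zero, and $(C_i)_Y$ is $w$-torsion. Now $G_Y$ is the convolution of $(C_i)_Y$ with $F$ and the remaining $C_j$, and Lemma \ref{tors}(2) applies.
\end{proof}

\begin{lemma}\label{global}
$G$ is $dw$-torsion.
\end{lemma}

\begin{proof}
Choose $p_0\in K_w$. As $p_0\notin Z$, radial projection from $p_0$ gives a continuous map $\varpi:Z\to S^{d-1}$. Define open sets
$$U_i=S^{d-1}\setminus\varpi\big(Z\cap\{\ell_i\ge w\}\big).$$
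These cover the sphere. Indeed, if the fiber $\varpi^{-1}(u)$ is empty then $u$ lies in every $U_i$. Otherwise let $p$ be the point of the fiber nearest to $p_0$, and choose $i$ with $\ell_i(p)<w$. Since $\ell_i(p_0)\ge w$, the affine function $\ell_i$ decreases along the ray from $p_0$ through $p$. So $\ell_i<w$ on the whole fiber, that is, $u\in U_i$.

Triangulate $S^{d-1}$ so finely that every simplex lies in some $U_i$. Let $Y_j\subset Z$ be the preimage of the $j$-skeleton, so that we have closed sets
$$\emptyset=Y_{-1}\subset Y_0\subset\dots\subset Y_{d-1}=Z .$$
The set $Y_j\setminus Y_{j-1}$ is the disjoint union of the preimages of the open $j$-simplices, and each of these is open and closed in it. Thus $G_{Y_j\setminus Y_{j-1}}$ is a finite direct sum of objects covered by Lemma \ref{local}, and is $w$-torsion. Applying Lemma \ref{tors}(3) to the distinguished triangles
$$G_{Y_j\setminus Y_{j-1}}\to G_{Y_j}\to G_{Y_{j-1}}\xrightarrow{+1}$$
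shows inductively that $G_{Y_j}$ is $(j+1)w$-torsion. Finally $G_{Y_{d-1}}=G$.
\end{proof}

By Lemmas \ref{retract}, \ref{global} and \ref{tors}(1), the object $F$ is $dw$-torsion. Lemma \ref{test}(1) then gives $b<dw$. Since $b<a$ was arbitrary we have $a\le dw$, and Theorem \ref{barrier} is proved. \qed

\end{document}
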